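\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Er}{\mathscr{E}}
\newcommand{\Qr}{\mathscr{Q}}
\newcommand{\Vr}{\mathscr{V}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ran}{\operatorname{Ran}}
\newcommand{\inn}{\mathrm{in}}
\def\bone{\mathbf{1}}
\def\rmi{{\rm i}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\title[A diamagnetic inequality for all eigenvalues]{A diamagnetic
inequality for all eigenvalues of discrete Laplacians and dominated
semigroups}
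\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the diamagnetic inequality from the ground state to every
eigenvalue. If the semigroup of $H$, acting on $\C^r$-valued functions,
is dominated by that of a scalar operator $H_0\geq 0$, then
$\lambda_{k+1}(H_0)\leq Cr\,\lambda_{rk+1}(H)$ with an absolute constant
$C$. The index and the order in $r$ are optimal. On graphs we allow
arbitrary real potentials, find the sharp constants for sums of
eigenvalues and for signed graphs, and give a Hardy weight which
determines all the eigenvalues of a magnetic Laplacian up to absolute
constants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Diamagnetism is one of the few properties shared by all magnetic fields.
In $\R^n$ it takes the form of Kato's inequality:
\begin{align}\label{e:kato}
\int_{\R^n}\big|\nabla |f|\big|^2\,dx\leq
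\int_{\R^n}|(\nabla-\rmi\mathbf{a})f|^2\,dx,
\quad\mbox{for } f\in\Cc_c^\infty(\R^n).
\end{align}
Hence a magnetic field never lowers the ground state energy. The map
$f\mapsto|f|$ does not preserve orthogonality, and the excited levels can
in fact go down. In this paper we show that each of them can only go down
by a universal factor. This requires no assumption on the field or on the
geometry, and it has a counterpart for non-abelian fields.

Let us describe the setting. A \emph{graph} $G=(\Vr,\Er,m)$ consists of
an at most countable set $\Vr$, a symmetric weight
$\Er:\Vr\times\Vr\to[0,\infty)$ which vanishes on the diagonal, and a
weight $m:\Vr\to(0,\infty)$. All graphs are locally finite, i.e.,
$\Er(x,\cdot)$ has finite support for each $x$. A \emph{connection of
rank $r$} is a family of unitary $r\times r$ matrices $\Phi_{x,y}$ such
that $\Phi_{y,x}=\Phi_{x,y}^*$. On the space $\Cc_c(\Vr;\C^r)$ of
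finitely supported functions we set
\[
\Qr_\Phi(f):=\frac12\sum_{x,y\in\Vr}\Er(x,y)\,|f(x)-\Phi_{x,y}f(y)|^2 .
\]
We denote by $\Delta_\Phi$ the associated Friedrichs extension in
$\ell^2(\Vr,m^2;\C^r)$. When $r=1$ and
$\Phi_{x,y}=e^{\rmi\theta_{x,y}}$, this is the \emph{magnetic Laplacian}
and we write $\Qr_\theta$ and $\Delta_\theta$. In particular, $\Delta_0$
is the usual scalar Laplacian. A potential $V:\Vr\to\R$ is identified
with the operator of multiplication by $V$. The $N$-th eigenvalue is
understood in the min-max sense:
\begin{align}\label{e:minmax}
\lambda_N(H):=\inf_{\dim E=N}\ \max_{f\in E,\,\|f\|=1}\langle f,Hf\rangle
\in[-\infty,+\infty].
\end{align}
Here $E$ consists of finitely supported functions in the case of a graph,
and lies in the form-domain in the case of an abstract operator. For a
semi-bounded operator, these numbers list the eigenvalues below the
essential spectrum and tend to $\inf\sigma_{\rm ess}(H)$.

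In \cite{Gol}, Gol\'enia proves a Hardy inequality for $\Delta_\theta$,
with a weight that is independent of $\theta$. For perturbations of
trees, he deduces that $\lambda_N(\Delta_\theta)$ is asymptotic to the
$N$-th smallest value of the weighted degree when the latter tends to
infinity, whatever the field is. This was extended to sparse graphs in
\cite{BGK}, and the field was brought into the estimates in \cite{BGKLM}.
These works compare the Laplacian with the degree in the form sense, so
they apply only when the two operators have the same form-domain. We ask
what a field can do to the eigenvalues of an arbitrary graph. Our main
result is the following.

\begin{theorem}\label{t:main}
There is an absolute constant $C$ with the following property. Let $G$ be
a graph, $\Phi$ a connection of rank $r$ and $V:\Vr\to\R$ any potential.
\begin{enumerate}
\item For all $k\in\N$,
\begin{align}\label{e:main}
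\lambda_{k+1}\Big(\frac1{Cr}\,\Delta_0+V\Big)\leq
\lambda_{rk+1}(\Delta_\Phi+V).
\end{align}
\item If $r=1$, then
$\lambda_N(\frac1{47}\Delta_0+V)\leq\lambda_N(\Delta_\theta+V)$ for all
$N\geq1$.
\item If $r=1$ and $e^{\rmi\theta}$ has values in $\{\pm1\}$, then
$\lambda_N(\frac14\Delta_0+V)\leq\lambda_N(\Delta_\theta+V)$ for all
$N\geq1$.
\item For all $1\leq N\leq r\,\sharp\Vr$,
\[
\sum_{j=1}^N\lambda_{\lceil j/r\rceil}\Big(\frac12\,\Delta_0+V\Big)\leq
\sum_{j=1}^N\lambda_j(\Delta_\Phi+V).
\]
\end{enumerate}
In \eqref{e:main}, the index $rk+1$ cannot be lowered and $Cr$ cannot be
replaced by a number smaller than $r$. The constants $1/4$ and $1/2$ are
sharp.
\end{theorem}

For non-negative potentials, (a) and (b) are not specific to graphs. They
follow from the domination of semigroups alone.

\begin{theorem}\label{t:dom}
There is an absolute constant $C_0$ with the following property. Let
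$(\Omega,\mu)$ be a $\sigma$-finite measure space. Let $H_0$ and $H$ be
non-negative self-adjoint operators in $L^2(\Omega)$ and
$L^2(\Omega;\C^r)$, respectively, such that
\begin{align}\label{e:dom}
|e^{-tH}f|\leq e^{-tH_0}|f| \ \mbox{ a.e.},\quad\mbox{for all } t>0
\mbox{ and } f\in L^2(\Omega;\C^r).
\end{align}
Then
\begin{align}\label{e:domev}
\lambda_{k+1}(H_0)\leq C_0\,r\,\lambda_{rk+1}(H),\quad\mbox{for all }
k\in\N.
\end{align}
If $r=1$, then $\lambda_N(H_0)\leq46\,\lambda_N(H)$ for all $N\geq1$.
\end{theorem}

For instance, \eqref{e:dom} holds for Schr\"odinger operators in $\R^n$
with $\mathbf a\in L^2_{\rm loc}$ and $0\leq V\in L^1_{\rm loc}$, see
\cite{Sim}. Therefore, in every dimension and for every $N$,
\[
\lambda_N(-\nabla^2+V)\leq
46\,\lambda_N\big(-(\nabla-\rmi\mathbf a)^2+V\big).
\]
It also holds for the Bochner Laplacian of a Hermitian bundle of rank $r$
over a closed manifold $M$, with $H_0$ the Laplace-Beltrami operator, see
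\cite{HSU}. Taking a flat bundle, we find that every Riemannian covering
$\widetilde M\to M$ with $r$ sheets satisfies
$\lambda_{k+1}(M)\leq C_0r\,\lambda_{rk+1}(\widetilde M)$.

We now compare with earlier work. The diamagnetic inequality with constant
$1$ fails for the number and for the sum of eigenvalues, by examples of
Avron, Herbst and Simon \cite{AHS} and of Lieb, see the survey
\cite{Fra}. Domination does give $\tr e^{-tH}\leq r\tr e^{-tH_0}$, see
\cite{HSU}, and it transfers bounds of power type on the counting
function, see \cite{Roz,Fra}. The closest result that we know is due to
Gallot and Meyer \cite{GM}. For a real bundle of rank $p$ they bound
$\lambda_{k+1}(H_0)$ by $\lambda_{(p+1)k}(H)$ times a constant of order
$p^2$, and they estimate sums of eigenvalues with a similar shift. Thus a
fixed proportion of the eigenvalues is lost. Such a loss cannot be
absorbed in a constant when the spectrum has large gaps or grows quickly,
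and on graphs any growth occurs, see \cite{Gol}. The localization
procedure behind the higher order Cheeger inequalities \cite{LOT,LLPP}
keeps the index when $r=1$, but its constants grow with $N$. For these
inequalities some growth is unavoidable, see \cite{LOT} and the sharp
result \cite{Li}. In \eqref{e:domev} no eigenvalue is lost and the
constant does not depend on $k$.

A magnetic field can raise the eigenvalues by an arbitrary factor, so
Theorem \ref{t:main} (b) has no direct converse. The missing term is a
Hardy weight. In contrast with that of \cite{Gol}, it is generated by the
field.

\begin{proposition}\label{p:hardy}
Let $G$ be a graph with a magnetic field $\theta$. There is a family
$(u_x)_{x\in\Vr}$ of unit vectors in a Hilbert space, independent of $m$,
such that
\begin{align}\label{e:W}
W_\theta(x):=\frac1{2m^2(x)}\sum_{y\in\Vr}\Er(x,y)\,
|u_x-e^{\rmi\theta_{x,y}}u_y|^2
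\end{align}
satisfies $W_\theta\leq\Delta_\theta$. Moreover, for every $U:\Vr\to\R$,
\begin{align}\label{e:allhardy}
U\leq\Delta_\theta\ \Longrightarrow\ U\leq\Delta_0+W_\theta\
\Longrightarrow\ U\leq2\Delta_\theta .
\end{align}
All inequalities are meant in the form sense on $\Cc_c(\Vr)$.
\end{proposition}

\begin{theorem}\label{t:two}
With $W_\theta$ as above, for all $V:\Vr\to\R$ and all $N\geq1$,
\[
\lambda_N\Big(\frac1{48}(\Delta_0+W_\theta)+V\Big)\leq
\lambda_N(\Delta_\theta+V)\leq
\lambda_N\big(47(\Delta_0+W_\theta)+V\big).
\]
In particular, if $V\geq0$, then $\Delta_\theta+V$ has no essential
spectrum if and only if $\Delta_0+W_\theta+V$ has none.
\end{theorem}

Up to absolute constants, this reduces to the non-magnetic case the
questions studied in \cite{Gol}: which potentials are controlled by
$\Delta_\theta$, when the spectrum is discrete, and how the eigenvalues
grow. An effective potential which gives a lower bound on graphs appears
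in \cite{CTT}. In $\R^n$, two-sided bounds are obtained in
\cite{She,Pog} under conditions on the field, and discreteness of the
spectrum is characterized in \cite{KMS}. These arguments rely on
decompositions into cubes, which are not available here.

We do not know the best constant in Theorem \ref{t:main} (b). It lies
between $1/47$ and $1/4$. The value of $C_0$ given by the proof is very
large and we make no attempt to optimize it.

The paper is arranged as follows. Section \ref{s:general} reduces the
problem to finite matrices. In Section \ref{s:mino} we treat sums of
eigenvalues and then prove \eqref{e:domev}. The key step is a splitting
of the graph into expanders and a remainder on which the counting
function doubles. Section \ref{s:mag} deals with $r=1$ by means of two
Hardy inequalities. In Section \ref{s:pot} a fixed point argument brings
in potentials of arbitrary sign. The examples which show optimality are
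in Section \ref{s:opt}.

\vskip1mm
\noindent\textbf{Notation:} We write $\N=\{0,1,\dots\}$ and $\T$ for the
unit circle of $\C$. Scalar products are antilinear in the first
variable, $\bone_S$ is the characteristic function of $S$, and
$\|\cdot\|_2$ is the Hilbert-Schmidt norm. We set
$N_\lambda(H):=\dim\ran\bone_{(-\infty,\lambda]}(H)$.

\section{General properties}\label{s:general}

\subsection{Finite systems}
We need a class which contains both finite graphs and heat kernels. A
\emph{system of rank $r$} consists of a finite set $X$, numbers
$\nu_x>0$, $c_x\geq0$ and $b_{xy}=b_{yx}\geq0$, and $r\times r$ matrices
$z_{xy}=z_{yx}^*$ of norm at most $1$. We allow $b_{xx}\neq0$. For
$f:X\to\C^r$ and $g:X\to\C$ we set
\begin{align*}
A(f)&:=\frac12\sum_{x,y}b_{xy}\Big(|f(x)|^2+|f(y)|^2
-2\re\langle f(x),z_{xy}f(y)\rangle\Big)+\sum_xc_x|f(x)|^2,\\
B(g)&:=\frac12\sum_{x,y}b_{xy}|g(x)-g(y)|^2+\sum_xc_x|g(x)|^2 .
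\end{align*}
All summands are non-negative. We use the same letters for the associated
operators in $\ell^2(X,\nu;\C^r)$ and $\ell^2(X,\nu)$. The operators
depend on $\nu$, whereas the forms do not. The system is
\emph{normalized} if $c_x+\sum_yb_{xy}\leq\nu_x$ for all $x$. In this
case $0\leq A\leq2$.

For a finite family $F=(f_j)$ we write $|F|:=(\sum_j|f_j|^2)^{1/2}$ and
$A(F):=\sum_jA(f_j)$, and similarly for $B$. Expanding the squares gives
\begin{align}\label{e:polar}
A(F)=B(|F|)+\sum_{x,y}b_{xy}\Big(|F|(x)\,|F|(y)
-\re\sum_j\langle f_j(x),z_{xy}f_j(y)\rangle\Big).
\end{align}
Each term of the last sum is non-negative. In particular
$B(|F|)\leq A(F)$, which is the analog of \eqref{e:kato}.

A set $S\subset X$ carries two systems. The forms $A_S$ and $B_S$ are the
restrictions of $A$ and $B$ to functions supported in $S$. This amounts
to adding $\sum_{y\notin S}b_{xy}$ to $c_x$. The \emph{inner} forms
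$A^\inn_S$ and $B^\inn_S$ are obtained by keeping only the pairs
$x,y\in S$ and by setting $c=0$. Both systems are normalized if the
original one is.

In the same way, the restrictions of $\Qr_\Phi$ and $\Qr_0$ to functions
supported in a finite set $X\subset\Vr$ are the forms $A$ and $B$ of a
system, with $\nu=m^2$. By \eqref{e:minmax}, the eigenvalues of such
restrictions decrease to those of the graph as $X$ increases to $\Vr$.
Hence \emph{it is enough to prove the inequalities of Theorems
\ref{t:main} and \ref{t:two} for these restrictions.}

\subsection{From semigroups to matrices}
Take a system and $U:X\to[0,\infty)$. Then $H=A+U$ and $H_0=B+U$ satisfy
\eqref{e:dom}. Indeed, for $s$ large, the norm of each block of $s-H$ is
at most the corresponding entry of $s-H_0$, and one expands
$e^{t(s-H)}$ in a power series. Conversely, dominated operators produce
systems.

\begin{lemma}\label{l:pf}
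Let $K=(K_{xy})_{x,y\in X}$ be a symmetric matrix with non-negative
entries and $\|K\|\leq1$. Let $R=(R_{xy})$ be a Hermitian matrix with
$r\times r$ blocks such that $\|R_{xy}\|\leq K_{xy}$. Then $1-R$ and
$1-K$ are unitarily equivalent to the operators $A$ and $B$ of a
normalized system, through multiplication by a positive function.
\end{lemma}
\proof The Perron-Frobenius Theorem, applied to each irreducible block of
$K$, gives $\psi>0$ with $K\psi\leq\psi$. Set $\nu_x:=\psi_x^2$,
$b_{xy}:=\psi_xK_{xy}\psi_y$, $c_x:=\nu_x-\sum_yb_{xy}$ and
$z_{xy}:=R_{xy}/K_{xy}$, with $z_{xy}:=0$ if $K_{xy}=0$. Then
$A(f)=\langle\psi f,(1-R)\psi f\rangle$ and
$B(g)=\langle\psi g,(1-K)\psi g\rangle$, where the scalar products refer
to the counting measure. \qed

\begin{lemma}\label{l:transfer}
Let $\alpha>0$ and $\beta\in(0,1)$. Suppose that
$N_\alpha(A)\leq rN_\beta(B)$ for every normalized system of rank $r$.
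Then, under the hypotheses of Theorem \ref{t:dom},
\[
\lambda_{k+1}(H_0)\leq\frac1\alpha\log\Big(\frac1{1-\beta}\Big)\,
\lambda_{rk+1}(H).
\]
\end{lemma}
\proof Take $\lambda>\lambda_{rk+1}(H)$ and $t:=\alpha/\lambda$. Since
$1-e^{-s}\leq s$, there is a space $E$ of dimension $rk+1$ on whose unit
sphere $\langle f,(1-e^{-tH})f\rangle<\alpha$. This property is stable
under small perturbations of a basis. So we may assume that $E$ lies in
the span of the functions $e_xv$, where $v\in\C^r$,
$e_x:=\mu(\Omega_x)^{-1/2}\bone_{\Omega_x}$, and $(\Omega_x)_{x\in X}$ is
a finite family of disjoint sets of finite positive measure. Define
\[
K_{xy}:=\langle e_x,e^{-tH_0}e_y\rangle\quad\mbox{and}\quad
\langle v,R_{xy}w\rangle:=\langle e_xv,e^{-tH}e_yw\rangle .
\]
By \eqref{e:dom}, Lemma \ref{l:pf} applies. The resulting system has
$N_\alpha(A)\geq rk+1$, so $N_\beta(B)\geq k+1$. Thus
$1-e^{-tH_0}\leq\beta$ on a space of dimension $k+1$. By the spectral
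theorem, $e^{-t\lambda_{k+1}(H_0)}\geq1-\beta$. It remains to let
$\lambda$ decrease to $\lambda_{rk+1}(H)$. \qed

\subsection{Isoperimetric inequalities}
For $S,T\subset X$ put $\nu(S):=\sum_{x\in S}\nu_x$,
$b(S,T):=\sum_{x\in S,y\in T}b_{xy}$ and $\partial(S):=B(\bone_S)$. If
$T$ and $T'$ are disjoint, then
\begin{align}\label{e:cut}
\partial(T)+\partial(T')=\partial(T\cup T')+2b(T,T').
\end{align}
We call a non-empty set $S$ \emph{$\varphi$-isolated} if
$\partial(S)\leq\varphi\,\nu(S)$. We call it an \emph{$h$-expander} if
\[
b(T,S\setminus T)\geq h\min\big(\nu(T),\nu(S\setminus T)\big),\quad
\mbox{for all }T\subset S.
\]
The following facts are classical, e.g., \cite{Chu,LOT}.

\begin{lemma}\label{l:cheeger}
Consider a normalized system.
\begin{enumerate}
\item The support of a real function $g\neq0$ contains a
$\varphi$-isolated set with $\varphi=\sqrt{2B(g)}/\|g\|$.
\item If $S$ is an $h$-expander, then $\lambda_2(B_S^\inn)\geq h^2/2$.
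\item If the functions $g_i$ have disjoint supports, then
$B(\sum_ig_i)\leq2\sum_iB(g_i)$.
\end{enumerate}
\end{lemma}
\proof We have $\int_0^\infty\nu(\{g^2>s\})\,ds=\|g\|^2$ and, by the
Cauchy-Schwarz inequality,
\[
\int_0^\infty\partial(\{g^2>s\})\,ds=
\frac12\sum_{x,y}b_{xy}|g(x)^2-g(y)^2|+\sum_xc_xg(x)^2
\leq\sqrt{2B(g)}\,\|g\|.
\]
This gives (a). For (b), let $g$ be real and orthogonal to the constants
on $S$, and let $a$ be a median of $g$. Applying (a) to $(g-a)_\pm$ in
the inner system and summing, we get
$B^\inn_S(g)\geq\frac{h^2}2\|g-a\|^2\geq\frac{h^2}2\|g\|^2$. For (c),
note that at most two of the $g_i$ are non-zero on a given pair
$\{x,y\}$. \qed

\section{Minorating the eigenvalues}\label{s:mino}

\subsection{Sums of eigenvalues}
We replace the modulus of a function by the modulus $|M|:=(M^*M)^{1/2}$
of a matrix. The inequality of Araki and Yamagami \cite{AY} states that
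\begin{align}\label{e:AY}
\big\||M|-|M'|\big\|_2^2\leq2\,\|M-M'\|_2^2 .
\end{align}
It extends to rectangular matrices by adding zero rows or columns.

\begin{proposition}\label{p:sums}
For every system of rank $r$, every $V:X\to\R$ and $N\leq r\,\sharp X$,
\[
\sum_{j=1}^N\lambda_{\lceil j/r\rceil}\Big(\frac12B+V\Big)\leq
\sum_{j=1}^N\lambda_j(A+V).
\]
\end{proposition}
\proof Let $F=(f_1,\dots,f_N)$ be the first orthonormal eigenvectors of
$A+V$. Let $M_x$ be the $r\times N$ matrix with columns $f_j(x)$, so that
$\sum_x\nu_xM_x^*M_x=1$. Let $\Psi$ be the family of the $N^2$ scalar
functions given by the entries of $|M_x|$. Then $|\Psi|=|F|$. If $z$ is
unitary, \eqref{e:AY} applied to $M_x$ and $zM_y$ gives
\[
\big\||M_x|-|M_y|\big\|_2^2\leq2\big(\|M_x\|_2^2+\|M_y\|_2^2
-2\re\tr(M_x^*zM_y)\big).
\]
Every contraction is an average of unitary matrices, so this also holds
for $z=z_{xy}$. Hence $B(\Psi)\leq2A(F)$.

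Set $\gamma:=\sum_{g\in\Psi}\langle g,\cdot\rangle g$. Then
$\tr\gamma=N$ and $\gamma=JJ^*$, where $J$ maps an $N\times N$ matrix $Z$
to the function $x\mapsto\tr(Z|M_x|)$. Since $Z|M_x|$ has rank at most
$r$,
\[
\|JZ\|^2\leq r\sum_x\nu_x\big\|Z|M_x|\big\|_2^2
=r\sum_x\nu_x\tr(ZM_x^*M_xZ^*)=r\|Z\|_2^2 .
\]
Thus $0\leq\gamma\leq r$. In an eigenbasis of $\frac12B+V$, the diagonal
entries of $\gamma$ belong to $[0,r]$ and their sum is $N$. Therefore
\[
\sum_{j=1}^N\lambda_{\lceil j/r\rceil}\Big(\frac12B+V\Big)\leq
\tr\Big(\gamma\Big(\frac12B+V\Big)\Big)\leq
A(F)+\sum_x\nu_xV(x)|F|^2(x).
\]
The right hand side equals $\sum_{j\leq N}\lambda_j(A+V)$. \qed

This proves Theorem \ref{t:main} (d). We shall use two consequences.

\begin{corollary}\label{c:sums}
For every system of rank $r$ and every $\varepsilon>0$,
\[
\lambda_2(B)\leq4r\,\lambda_{r+1}(A)\quad\mbox{and}\quad
N_{\varepsilon/4}(A)\leq2r\,N_\varepsilon(B).
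\]
\end{corollary}
\proof If $rk<N\leq r\,\sharp X$, Proposition \ref{p:sums} gives
$(N-rk)\lambda_{k+1}(B)\leq2N\lambda_N(A)$. The choice $k=1$, $N=r+1$
yields the first bound, both sides being infinite if $\sharp X=1$. Now
take $k=N_\varepsilon(B)$ and $N=N_{\varepsilon/4}(A)$. Either $N\leq rk$
or $(N-rk)\varepsilon\leq N\varepsilon/2$. In both cases $N\leq2rk$. \qed

\subsection{Splitting the graph}
The first bound in Corollary \ref{c:sums} has the right index, but it
only concerns $k=1$. The second one holds at all energies, but it loses
a factor $2$. We shall use the first one on expanders, and the second one
on a remainder where the factor $2$ can be recovered. Only the scalar
form $B$ is involved in this step. We fix
\[
\varepsilon_0:=10^{-11}\quad\mbox{and}\quad h:=1/288 .
\]

\begin{proposition}\label{p:split}
Every normalized system has a partition
$X=S_1\cup\dots\cup S_n\cup Y$, where possibly $n=0$ or $Y=\emptyset$,
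such that each $S_i$ is an $h$-expander and
\[
n+2N_{\varepsilon_0}(B_Y)\leq N_{1/2}(B).
\]
\end{proposition}

Partitions into expanders are constructed in \cite{OT} under a spectral
gap assumption, with constants that depend on the number of parts. Here
there is no assumption and the constants are absolute. We first show that
a counting function which fails to double produces many isolated sets.
The use of the angular distance and of cut-offs in the spectral embedding
is borrowed from \cite{LOT}.

\begin{lemma}\label{l:many}
Consider a normalized system and set $l:=N_{\varepsilon_0}(B)$. If
$N_{1/4}(B)<2l$, then there are at least $l/256$ disjoint
$\frac1{16}$-isolated sets.
\end{lemma}
\proof Note that $l\geq1$. Let $F:X\to\R^l$ be given by the first $l$
real orthonormal eigenvectors of $B$, so that
$B(F)\leq\varepsilon_0l$. On $X':=\{F\neq0\}$ we set
\[
v_x:=\frac{F(x)}{|F(x)|},\qquad\rho_x:=\nu_x|F(x)|^2,\qquad
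d(x,y):=\arccos|\langle v_x,v_y\rangle| .
\]
Then $d$ is a pseudo-metric, and we denote its closed balls by $D(x,s)$.
The measure $\rho$ has mass $l$. By orthonormality,
\begin{align}\label{e:isotropy}
\sum_y\rho_y\langle v_x,v_y\rangle^2=1,\quad\mbox{and hence}\quad
\rho\big(D(x,\pi/4)\big)\leq2,\quad\mbox{for all }x\in X'.
\end{align}

Take $p:=100$. Let $\Psi$ be the family of the components of
$|F(x)|\,v_x^{\otimes p}$, extended by $0$ outside $X'$. Since
$1-s^p\leq p(1-s)$ on $[-1,1]$, \eqref{e:polar} with $z=1$ gives
$B(\Psi)\leq pB(F)$. Set
$\gamma:=\sum_{g\in\Psi}\langle g,\cdot\rangle g$ and
$P:=\bone_{[0,1/4]}(B)$. As $1-P\leq4B$, we have
$\tr(P\gamma)\geq l-4p\varepsilon_0l\geq l/2$. The rank of $P$ is less
than $2l$, so the Cauchy-Schwarz inequality yields
\[
\sum_{x,y}\rho_x\rho_y\langle v_x,v_y\rangle^{2p}=\tr(\gamma^2)\geq
\frac{(l/2)^2}{2l}=\frac l8 .
\]
By \eqref{e:isotropy}, the pairs with $d(x,y)>\pi/16$ contribute at most
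$l\cos^{2p-2}(\pi/16)\leq l/16$. Hence
$\sum_x\rho_x\,\rho(D(x,\pi/16))\geq l/16$. Using \eqref{e:isotropy}
again, we see that
\[
Z:=\{x\in X',\ \rho(D(x,\pi/16))\geq1/32\}\quad\mbox{satisfies}\quad
\rho(Z)\geq l/64 .
\]

Let $x_1,\dots,x_J$ be a maximal family in $Z$ with mutual distances
greater than $\pi/4$. The balls $D(x_j,\pi/4)$ cover $Z$, so
$J\geq l/128$. Define
\[
g_j(y):=\big(|\langle v_{x_j},F(y)\rangle|-\cos(\pi/8)\,|F(y)|\big)_+ .
\]
These functions are supported in the disjoint balls $D(x_j,\pi/8)$. On
$D(x_j,\pi/16)$ we have $g_j\geq|F|/20$, so $\|g_j\|^2\geq1/12800$.
Moreover $g_j\leq|F|$ and $|g_j(x)-g_j(y)|\leq2|F(x)-F(y)|$. At most two
indices $j$ contribute to a given pair $\{x,y\}$. Therefore
\[
\sum_jB(g_j)\leq8B(F)\leq1024\,\varepsilon_0J .
\]
So at least $J/2$ of the $g_j$ satisfy
$B(g_j)\leq2048\,\varepsilon_0\leq\|g_j\|^2/512$. We conclude with Lemma
\ref{l:cheeger} (a). \qed

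\proof[Proof of Proposition \ref{p:split}]
Let $S_1,\dots,S_n$ be a maximal family of disjoint $\frac14$-isolated
$h$-expanders, and let $Y$ be the complement of their union. We apply
Lemma \ref{l:cheeger} (c) on the space spanned by the $\bone_{S_i}$ and
by $\ran\bone_{[0,1/4]}(B_Y)$. This gives
\[
n+N_{1/4}(B_Y)\leq N_{1/2}(B).
\]
It remains to prove that $N_{1/4}(B_Y)\geq2l$, where
$l:=N_{\varepsilon_0}(B_Y)$.

We claim that, for $\varphi\leq1/4$, every $\varphi$-isolated set
$S\subset Y$ contains two disjoint $(\varphi+2h)$-isolated sets. We may
assume that $S$ is minimal for inclusion among $\varphi$-isolated sets.
By maximality of the family $(S_i)$, it is not an $h$-expander. So $S$ is
the disjoint union of non-empty sets $T$ and $T'$ with
$b(T,T')<h\min(\nu(T),\nu(T'))$. By minimality,
$\partial(T')>\varphi\,\nu(T')$. Then \eqref{e:cut} gives
\[
\partial(T)\leq\varphi\,\nu(S)-\varphi\,\nu(T')+2h\,\nu(T)
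=(\varphi+2h)\,\nu(T).
\]
The same holds for $T'$, and the claim follows.

Suppose that $N_{1/4}(B_Y)<2l$. Lemma \ref{l:many}, applied to $B_Y$,
provides at least $l/256$ disjoint $\frac1{16}$-isolated subsets of $Y$.
We split all of them nine times by means of the claim. Since
$1/16+18h=1/8$, we obtain at least $2l$ disjoint $\frac18$-isolated
subsets of $Y$. By Lemma \ref{l:cheeger} (c), $N_{1/4}(B_Y)\geq2l$, which
is a contradiction. \qed

\subsection{Counting without loss}
We now combine the two bounds. A dimension count with local eigenvalues
is also used in \cite{Li}, in order to reach the exact index in the
higher order Cheeger inequality.

\begin{proposition}\label{p:count}
Set $\alpha_0:=h^2\varepsilon_0/384$. Every normalized system of rank $r$
satisfies
\[
N_{\alpha_0/r}(A)\leq r\,N_{1/2}(B).
\]
\end{proposition}
\proof Take the partition of Proposition \ref{p:split}. By Lemma
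\ref{l:cheeger} (b) and Corollary \ref{c:sums},
\[
\lambda_{r+1}(A^\inn_{S_i})\geq\frac{h^2}{8r},\quad\mbox{for all }i.
\]
Let $E:=\ran\bone_{[0,\alpha_0/r]}(A)$. Let $E'$ be the space of those
$f\in E$ whose restriction to each $S_i$ is orthogonal to the first $r$
eigenvectors of $A^\inn_{S_i}$. Then $\dim E'\geq\dim E-rn$. For
$f\in E'$ with $\|f\|=1$, we have
\[
\|\bone_{X\setminus Y}f\|^2\leq\frac{8r}{h^2}\sum_iA^\inn_{S_i}(f)\leq
\frac{8r}{h^2}A(f)\leq\frac{\varepsilon_0}{48}=:\delta .
\]
Since $0\leq A\leq2$ and $A(f)\leq\delta$, we infer
\[
A(\bone_Yf)\leq2A(f)+2A(\bone_{X\setminus Y}f)\leq6\delta
\quad\mbox{and}\quad\|\bone_Yf\|^2\geq1/2 .
\]
Thus $f\mapsto\bone_Yf$ is injective on $E'$, and
$A_Y\leq12\delta=\varepsilon_0/4$ on its range. By Corollary
\ref{c:sums} and Proposition \ref{p:split},
\[
\dim E\leq rn+N_{\varepsilon_0/4}(A_Y)\leq
r\big(n+2N_{\varepsilon_0}(B_Y)\big)\leq rN_{1/2}(B).
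\]
This is the announced bound. \qed

Together with Lemma \ref{l:transfer}, this proves \eqref{e:domev} with
$C_0=\alpha_0^{-1}\log2$.

\section{The case of magnetic fields}\label{s:mag}

In this section $r=1$. We give a second and independent argument. It
yields a reasonable constant and it can be reversed.

\subsection{An optimal gauge}
We choose a gauge which minimizes the total frustration. The point is
that its local frustration is then a Hardy weight. The integration over
level sets is the one used for the magnetic Cheeger inequality in
\cite{BSS,LLPP}. In $\R^n$, gauges are optimized on individual cubes in
\cite{KMS}.

\begin{proposition}\label{p:gauge}
For every normalized system of rank $1$, there are $\sigma:X\to\T$ and
$\omega:X\to[0,\infty)$ such that, for all $f:X\to\C$,
\begin{align}
\label{e:g1}
\langle f,\omega f\rangle&\leq\sqrt{8A(f)}\,\|f\|,\\
\label{e:g2}
\big|A(\sigma f)^{1/2}-B(f)^{1/2}\big|&\leq\langle f,\omega f\rangle^{1/2}.
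\end{align}
\end{proposition}
\proof Let $\sigma$ minimize $A$ on $\T^X$. After replacing $z_{xy}$ by
$\overline{\sigma_x}z_{xy}\sigma_y$, we may assume that $\sigma=1$. Set
\[
\omega(x):=\frac1{\nu_x}\sum_yb_{xy}(1-\re z_{xy}).
\]
Take $f$ with $\|f\|=1$ and write $f=|f|\tau$, where $\tau\in\T^X$. Put
$\zeta_{xy}:=\overline{\tau_x}\tau_y$ and $a:=B(|f|)$. By
\eqref{e:polar},
\begin{align}\label{e:AB}
\begin{split}
A(f)&=a+\sum_{x,y}b_{xy}|f(x)f(y)|\big(1-\re(z_{xy}\zeta_{xy})\big),\\
B(f)&=a+\sum_{x,y}b_{xy}|f(x)f(y)|\big(1-\re\zeta_{xy}\big).
\end{split}
\end{align}

Given $S\subset X$, let $\sigma^\pm$ be equal to $\pm\tau$ on $S$ and to
$1$ elsewhere. The inequality $2A(1)\leq A(\sigma^+)+A(\sigma^-)$ reads
\[
\sum_{x\in S\text{ or }y\in S}b_{xy}(1-\re z_{xy})\leq
\sum_{x,y\in S}b_{xy}\big(1-\re(z_{xy}\zeta_{xy})\big)
+2b(S,X\setminus S).
\]
We take $S=\{|f|^2>s\}$ and integrate over $s>0$. The terms on the left
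get the weight $\max(|f(x)|,|f(y)|)^2$. Those of the sum on the right get
the weight $\min(|f(x)|,|f(y)|)^2$. Hence
\[
\langle f,\omega f\rangle\leq A(f)-a+
\sum_{x,y}b_{xy}\big||f(x)|^2-|f(y)|^2\big|\leq A(f)-a+\sqrt{8a},
\]
by the Cauchy-Schwarz inequality. The function $s\mapsto\sqrt{8s}-s$
increases on $[0,2]$ and $a\leq A(f)\leq2$. This gives \eqref{e:g1}.

Let $|z|\leq1$ and $\zeta\in\T$. The triangle inequality for the unit
vectors $(z,\sqrt{1-|z|^2})$, $(1,0)$ and $(\overline\zeta,0)$ of $\C^2$
gives
\[
\Big|\sqrt{1-\re(z\zeta)}-\sqrt{1-\re\zeta}\Big|\leq\sqrt{1-\re z}.
\]
By \eqref{e:AB} and Minkowski's inequality, the square of the left hand
side of \eqref{e:g2} is thus at most
$\sum_{x,y}b_{xy}|f(x)f(y)|(1-\re z_{xy})\leq\langle f,\omega f\rangle$.
\qed

\proof[End of the proof of Theorem \ref{t:dom}]
Consider a normalized system of rank $1$. If $\|f\|=1$ and
$A(f)\leq1/50$, then $\langle f,\omega f\rangle\leq2/5$ by \eqref{e:g1}.
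Note that
\begin{align}\label{e:num}
\big(\sqrt{1/50}+\sqrt{2/5}\big)^2<3/5\quad\mbox{and}\quad
50\log(5/2)<46 .
\end{align}
So \eqref{e:g2} gives $B(\overline\sigma f)\leq3/5$. Multiplication by
$\overline\sigma$ is unitary, hence $N_{1/50}(A)\leq N_{3/5}(B)$. We
conclude with Lemma \ref{l:transfer}. \qed

\subsection{A Hardy inequality}
We now minimize the frustration of the graph itself, among unit vectors
of arbitrary dimension. On a finite graph this is the semidefinite
relaxation of angular synchronization, see \cite{Sin}, and the Hardy
inequality is its optimality condition.

\proof[Proof of Proposition \ref{p:hardy}]
Let $X\subset\Vr$ be finite. For a family $u=(u_x)_{x\in X}$ of unit
vectors, set
\[
I(u):=\sum_{x,y\in X}\Er(x,y)(1-\kappa_{xy}),\quad\mbox{where }
\kappa_{xy}:=\re\langle u_x,e^{\rmi\theta_{x,y}}u_y\rangle .
\]
Such a family spans a space of dimension at most $\sharp X$. Hence $I$
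has a minimizer $u$ among the families in all Hilbert spaces. Given
$f\in\Cc_c(\Vr)$ and a small real $t$, let
$u^t_x:=(\sqrt{1-t^2|f(x)|^2}\,u_x,\,tf(x))$. Then
\[
0\leq I(u^t)-I(u)=t^2\sum_{x,y\in X}\Er(x,y)\Big(\kappa_{xy}|f(x)|^2
-\re\big(\overline{f(x)}e^{\rmi\theta_{x,y}}f(y)\big)\Big)+O(t^4).
\]
It follows that
\[
\sum_{x,y\in X}\Er(x,y)(1-\kappa_{xy})|f(x)|^2\leq\Qr_\theta(f).
\]
Let $X$ increase to $\Vr$. Along a subsequence, the kernels
$\langle u_x,u_y\rangle$ converge pointwise. The limit is positive
semi-definite and equals $1$ on the diagonal, so it is the Gram kernel of
a family $(u_x)_{x\in\Vr}$ of unit vectors. By local finiteness we can
pass to the limit in the last inequality. We get
$W_\theta\leq\Delta_\theta$.

Next, given $f\in\Cc_c(\Vr)$, let $(g_j)$ be the components of
$x\mapsto|f(x)|u_x$ in an orthonormal basis of the span of its values.
By \eqref{e:polar} and $2|f(x)f(y)|\leq|f(x)|^2+|f(y)|^2$,
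\begin{align}\label{e:lift}
\sum_j|g_j|^2=|f|^2\quad\mbox{and}\quad
\sum_j\Qr_\theta(g_j)\leq\Qr_0(f)+\langle f,W_\theta f\rangle .
\end{align}
Testing $U\leq\Delta_\theta$ on the $g_j$ gives the first implication in
\eqref{e:allhardy}. For the second one, we test on $|f|$ and use that
$\Qr_0(|f|)+\langle f,W_\theta f\rangle\leq2\Qr_\theta(f)$. \qed

Fix a finite set $X\subset\Vr$ and let $A$ and $B$ be the restrictions of
$\Qr_\theta$ and $\Qr_0$. We set
\[
B^W(f):=B(f)+\sum_xm^2(x)W_\theta(x)|f(x)|^2 .
\]
This is the form of a system of rank $1$ with $z=1$.

\begin{lemma}\label{l:upper}
For every measure $\nu>0$ on $X$, every $U\geq0$ and every $N$, one has
$\lambda_N(A+U)\leq46\,\lambda_N(B^W+U)$ in $\ell^2(X,\nu)$.
\end{lemma}
\proof Take $\lambda>\lambda_N(B^W+U)$, and let $E$ be a space of
dimension $N$ on which $B^W+U\leq\lambda$. Set $t:=1/(50\lambda)$,
\[
\tilde A:=1-e^{-t(A+U)}\quad\mbox{and}\quad\tilde B:=1-e^{-t(B+U)} .
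\]
Lemma \ref{l:pf} applies to these two heat kernels, and its unitary map
commutes with multiplication operators. So there are $\sigma$ and
$\omega$ for which $\tilde A$ and $\tilde B$ satisfy \eqref{e:g1} and
\eqref{e:g2}.

Let $f\in E$ with $\|f\|=1$, and take $(g_j)$ as in \eqref{e:lift}. Then
$\tilde B(f)\leq1/50$ and $\sum_j\tilde A(g_j)\leq1/50$. By \eqref{e:g1}
and the Cauchy-Schwarz inequality,
\[
\langle f,\omega f\rangle=\sum_j\langle g_j,\omega g_j\rangle\leq
\sum_j\sqrt{8\tilde A(g_j)}\,\|g_j\|\leq2/5 .
\]
Now \eqref{e:g2} and \eqref{e:num} give $\tilde A\leq3/5$ on $\sigma E$.
Hence $\lambda_N(A+U)\leq t^{-1}\log(5/2)\leq46\lambda$. \qed

\subsection{Signed graphs}
If a multiple of $\theta$ is trivial, a topological argument is
available. The case $n=2$ of the next statement is Theorem
\ref{t:main} (c).

\begin{proposition}\label{p:signed}
For all integers $n,N\geq1$ and all $V:\Vr\to\R$,
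\[
\lambda_N(n^{-2}\Delta_{n\theta}+V)\leq\lambda_N(\Delta_\theta+V).
\]
\end{proposition}
\proof We restrict both operators to a finite set with at least $N$
points. Let $E$ be spanned by the first $N$ eigenvectors of
$\Delta_\theta+V$. Let $P$ be the orthogonal projection on the first
$N-1$ eigenvectors of $n^{-2}\Delta_{n\theta}+V$. Define
$\chi(s\zeta):=s\zeta^n$ for $s\geq0$ and $\zeta\in\T$. The map
$\chi:\C\to\C$ is $n$-Lipschitz and satisfies
$\chi(\zeta w)=\zeta^n\chi(w)$. Therefore
\[
|\chi\circ f|=|f|\quad\mbox{and}\quad
\Qr_{n\theta}(\chi\circ f)\leq n^2\Qr_\theta(f).
\]
On the unit sphere of $E$, the map $f\mapsto P(\chi\circ f)$ defines a
continuous section of the bundle $\mathcal O(n)^{\oplus(N-1)}$ over
$\C P^{N-1}$. Its Euler number is $n^{N-1}\neq0$, so the section vanishes
at some $f$. Then $\chi\circ f$ is a unit vector in $\ker P$ on which the
form of $n^{-2}\Delta_{n\theta}+V$ is at most
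$\lambda_N(\Delta_\theta+V)$. \qed

\section{Potentials of arbitrary sign}\label{s:pot}

In Theorem \ref{t:dom} and Lemma \ref{l:upper} the potential is
non-negative and is multiplied by the constant. On the other hand, these
estimates hold for every measure. We show that this freedom allows one to
put the constant on the kinetic energy alone.

\begin{proposition}\label{p:fixed}
Consider two systems on the same set $X$, of any ranks, with forms
$(A_1,B_1)$ and $(A_2,B_2)$ such that $B_2\leq B_1$. Let
$\Lambda\geq1$ and $N_1,N_2\geq1$. Suppose that, for every measure on $X$
with positive weights and every $U\geq0$,
\begin{align}\label{e:weak}
\lambda_{N_2}(A_2+U)\leq\Lambda\,\lambda_{N_1}(A_1+U).
\end{align}
Then, for every such measure $\nu$ and every $V:X\to\R$,
\[
\lambda_{N_2}\Big(\frac1{\Lambda+1}A_2+V\Big)\leq\lambda_{N_1}(A_1+V).
\]
\end{proposition}
\proof We may assume that the right hand side is finite and, after adding
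a constant to $V$, that it is $0$. Let $E$ be a space of dimension $N_1$
on which $A_1+V\leq0$. Let $P$ be the orthogonal projection on the first
$N_2-1$ eigenvectors of $(\Lambda+1)^{-1}A_2+V$.

A non-negative operator can be written as
$T=\sum_j\langle f_j,\cdot\rangle f_j$. Its density
$\rho_T:=\sum_j|f_j|^2$ is a linear function of $T$. For $w\in[0,1]^X$,
the space $Z_w:=\{g,\ P(wg)=0\}$ has codimension at most $N_2-1$. Let
$\Kc_w$ be the compact convex set of pairs $(T,\gamma)$ of non-negative
operators such that $\ran T\subset E$, $\ran\gamma\subset Z_w$,
$\tr T=1$,
\begin{align}\label{e:Kw}
\rho_T\leq\rho_\gamma\leq\Lambda\rho_T\quad\mbox{and}\quad
\tr(A_2\gamma)\leq\Lambda\tr(A_1T).
\end{align}

We first show that $\Kc_w\neq\emptyset$. Consider the compact convex set
of pairs of non-negative operators with the required ranges and with
$\tr T+\tr\gamma=1$. If one of them satisfies \eqref{e:Kw}, then $T\neq0$
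and we rescale. Otherwise, by separation from an orthant, there are
non-negative $p,q\in\R^X$ and $s\geq0$ such that
\[
\sum_xp_x(\rho_T-\rho_\gamma)(x)+\sum_xq_x(\rho_\gamma-\Lambda\rho_T)(x)
+s\big(\tr(A_2\gamma)-\Lambda\tr(A_1T)\big)>0
\]
on this set. By compactness we may take $p>0$ and $s>0$, and then $s=1$.
Choosing in turn $\gamma=0$ and $T=0$, we get
\begin{align*}
\Lambda\Big(A_1(f)+\sum_xq_x|f(x)|^2\Big)&<\sum_xp_x|f(x)|^2,
&&\mbox{for }f\in E\setminus\{0\},\\
A_2(g)+\sum_xq_x|g(x)|^2&>\sum_xp_x|g(x)|^2,
&&\mbox{for }g\in Z_w\setminus\{0\}.
\end{align*}
This contradicts \eqref{e:weak} for the measure $p$ and $U=q/p$.

Note that $\Kc_w\subset\Kc_0$. On the compact convex set
$[0,1]^X\times\Kc_0$, consider the set-valued map
\[
(w,T,\gamma)\mapsto\big\{w'\in[0,1]^X,\
w'\sqrt{\rho_\gamma}=\sqrt{\rho_T}\big\}\times\Kc_w .
\]
Its values are non-empty and convex. Its graph is closed, because
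$\ran\gamma\subset Z_w$ means $Pw\gamma=0$. By Kakutani's Theorem
\cite{Kak}, it has a fixed point $(w,T,\gamma)$.

Let $F=(f_j)$ and $\Psi=(g_j)$ be families in $E$ and $Z_w$ which
represent $T$ and $\gamma$. Then $|w\Psi|=|F|$. Replacing $\Psi$ by
$w\Psi$ multiplies each term of the last sum in \eqref{e:polar} by
$w_xw_y\leq1$. Hence
\[
A_2(w\Psi)\leq B_2(|F|)+A_2(\Psi)\leq B_1(|F|)+\Lambda A_1(F)
\leq(\Lambda+1)A_1(F).
\]
The families $w\Psi$ and $F$ have the same potential energy, so
\[
\sum_j\Big\langle wg_j,\Big(\frac1{\Lambda+1}A_2+V\Big)wg_j\Big\rangle
\leq\sum_j\langle f_j,(A_1+V)f_j\rangle\leq0 .
\]
The functions $wg_j$ lie in $\ker P$ and are not all zero. Thus some
non-zero vector of $\ker P$ has non-positive energy, as required. \qed

\proof[Proof of Theorem \ref{t:main} {\rm (a)} and {\rm (b)}]
Let $A$ and $B$ be the restrictions of $\Qr_\Phi$ and $\Qr_0$ to a finite
set. Take $A_1=A$, $A_2=B_1=B_2=B$, $N_1=rk+1$ and $N_2=k+1$. By Theorem
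\ref{t:dom}, \eqref{e:weak} holds with $\Lambda=C_0r$, and with
$\Lambda=46$ if $r=1$. Proposition \ref{p:fixed} gives (a), with
$C=C_0+1$, and (b). \qed

\proof[Proof of Theorem \ref{t:two}]
We apply Theorem \ref{t:main} (b) to the weight $\frac{47}{48}\Er$ and
the potential $\frac1{48}W_\theta+V$. As $W_\theta\leq\Delta_\theta$, we
get
\[
\lambda_N\Big(\frac1{48}(\Delta_0+W_\theta)+V\Big)\leq
\lambda_N\Big(\frac{47}{48}\Delta_\theta+\frac1{48}W_\theta+V\Big)\leq
\lambda_N(\Delta_\theta+V).
\]
For the upper bound we use Proposition \ref{p:fixed} with $A_1=B_1=B^W$,
$(A_2,B_2)=(A,B)$, $N_1=N_2=N$ and the potential $V/47$. Its hypothesis
holds with $\Lambda=46$ by Lemma \ref{l:upper}. Finally, if $V\geq0$, the
two bounds show that $\lambda_N(\Delta_\theta+V)$ and
$\lambda_N(\Delta_0+W_\theta+V)$ agree up to a factor $48$. So they tend
to infinity together. \qed

\section{Optimality}\label{s:opt}

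The next three examples complete the proof of Theorem \ref{t:main}. In
all of them $V=0$, $m=1$ and $\Er$ has values in $\{0,1\}$.

\subsection{The index}
Let $k\geq1$. Take a finite graph with $k$ connected components and at
least one edge, and let $\Phi$ be the identity. Then
$\lambda_{rk}(\Delta_\Phi)=0<\lambda_{k+1}(\Delta_0)$. So $rk+1$ cannot
be replaced by $rk$, whatever the constant is.

\subsection{The dependence on the rank}
Take the complete graph on $\{0,\dots,r\}$, for which
$\lambda_2(\Delta_0)=r+1$. Let $(e_i)$ be the canonical basis of
$\C^{r+1}$. To the vertex $i$ we attach the space $e_i^\perp$, identified
with $\C^r$ through the other basis vectors. Let
$\Phi_{i,j}:e_j^\perp\to e_i^\perp$ be induced by the transposition of
$e_i$ and $e_j$. For $v\in\C^{r+1}$, set $f_v(i):=v-v_ie_i$. Then
$f_v(i)-\Phi_{i,j}f_v(j)=(v_j-v_i)e_j$, so that
\[
\|f_v\|^2=r|v|^2\quad\mbox{and}\quad
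\Qr_\Phi(f_v)=\sum_{i<j}|v_i-v_j|^2\leq(r+1)|v|^2 .
\]
Hence $\lambda_2(\Delta_0)\geq r\,\lambda_{r+1}(\Delta_\Phi)$. The factor
$r$ is therefore necessary in \eqref{e:main} and in \eqref{e:domev}.
Since the $\Phi_{i,j}$ are permutation matrices, this is already so for
coverings of graphs.

\subsection{The constants $1/4$ and $1/2$}
Take the cycle of length $n$, with $e^{\rmi\theta}=-1$ on one edge and
$e^{\rmi\theta}=1$ on the others. Then
\[
\lambda_1(\Delta_\theta)=\lambda_2(\Delta_\theta)=2-2\cos\frac\pi n,
\qquad\lambda_1(\Delta_0)=0,\qquad
\lambda_2(\Delta_0)=2-2\cos\frac{2\pi}n .
\]
As $n\to\infty$, the ratio $\lambda_2(\Delta_\theta)/\lambda_2(\Delta_0)$
tends to $1/4$. The ratio of the sums of the first two eigenvalues tends
to $1/2$. The direct sum of $r$ copies of this connection, with $N=2r$,
shows that $1/2$ is sharp in every rank.

\end{document}
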